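\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\Ti}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Global weak solutions for viscoelasticity and non-resistive MHD: the effect of stretching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a viscous incompressible fluid which carries a frozen-in field, in a bounded domain of dimension $d\geq2$. This covers Hookean viscoelasticity and magnetohydrodynamics without resistivity. We prove that global weak solutions in the energy class exist for all finite energy data whose field is non-zero almost everywhere, a condition which is automatic in the elastic case. The solutions are strongly continuous in time and satisfy the energy inequality up to an arbitrarily small error. For a dense set of data we obtain infinitely many Leray--Hopf solutions. Finally, for smooth planar ideal magnetohydrodynamic flows with circulation at the wall, a turbulent boundary layer removes the error and yields infinitely many global admissible solutions.
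\end{abstract}

\section{Introduction}

Two classical models couple the Navier--Stokes equations to a field $B$ which is transported and stretched by the flow and acts back on it through the stress $BB^T$. In magnetohydrodynamics (MHD) without resistivity, $B$ is the magnetic field. In Hookean viscoelasticity, that is, the Oldroyd model with infinite relaxation time, it is the deformation gradient. In both cases the energy controls the velocity exactly as in Leray's theory. However, it controls $B$ only in $L^2$, so that one cannot pass to the limit in $BB^T$.

For this reason the existence of global weak solutions for large data has been a long-standing open problem, even in two dimensions and for smooth data; see \cite{lin,hulin}. Classical solutions are known to exist for short times or near equilibrium \cite{llz,leiliuzhou,fmrr,linxuzhang}. Hu and Lin \cite{hulin} constructed weak solutions of the planar viscoelastic system for discontinuous data close to equilibrium. For large data there are dissipative solutions, in which the momentum equation contains a defect measure \cite{kalousek}. The large data theorems of \cite{lionsmasmoudi,masmoudi} concern corotational or finitely extensible models, which have additional structure.

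For the Euler equations a defect of this kind can be removed by convex integration \cite{euler1,euler2}, at the cost of some energy. This gave weak solutions for all data, with a jump of the energy at the initial time \cite{wiedemann}; the jump was recently eliminated in \cite{admissible}. Our construction near a wall follows the work of Bardos, Sz\'ekelyhidi and Wiedemann \cite{bsw}, which builds on \cite{vortex}. There the defect is introduced on purpose. It is a stress supported in a thin layer at a wall or a vortex sheet, and the energy which it takes from the mean flow pays for the convex integration.

Convex integration also applies to ideal MHD in three dimensions \cite{bbv,fls,epp}. The planar case is more rigid: the mean-square magnetic potential is conserved, and the magnetic field cannot be switched on and off \cite{fls}. Viscosity is a more serious obstacle. The known schemes generate stress by oscillations of the velocity, and for the Navier--Stokes equations these do not stay in the energy class \cite{bv}.

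In this paper we let the field generate the stress. Two successive shears, one inside the other, stretch $B$ by the product of their slopes. They can be arranged to change $BB^T$ by a prescribed amount while changing the velocity arbitrarily little in $L^\infty_tH^1_x$. This leads to a subsolution criterion in the energy class. We then construct subsolutions with a small stress that extracts energy from the mean flow. For general data the stress acts where the strain is largest, and the energy it extracts gives the compactness that the original system lacks. For an ideal fluid near a wall it is a boundary layer, as in \cite{bsw}.

Several tools are borrowed. Volume-preserving diffeomorphisms were used in \cite{epp} to keep the induction equation exact along an iteration. Concentrated profiles go back to \cite{bv,modena}, and amplification by alternating shears is familiar from dynamo theory \cite{arnold}. The staggered cut-offs and the construction of wild data follow \cite{euler2}, and the Gr\"onwall argument for the energy defect is of the type used in \cite{bds}. To our knowledge, the convex integration in the energy class and the resulting existence and non-uniqueness theorems are new.

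\section{Statement of the main results}

\subsection{Formulation of the equations}

Let $\Omega\subset\Real^d$, $d\geq2$, be a bounded Lipschitz domain, and let $\nu\geq0$. We consider
\begin{equation}\label{system}
\begin{aligned}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p&=\dv(BB^T),\\
\partial_tB+u\cdot\nabla B&=(\nabla u)B,\\
\dv u=0,\qquad \dv B^j&=0,
\end{aligned}
\end{equation}
where $B$ is a $d\times k$ matrix with columns $B^j$. The velocity vanishes on $\partial\Omega$ if $\nu>0$ and is tangent to $\partial\Omega$ if $\nu=0$. MHD is the case $k=1$. Viscoelasticity is the case $k=d$, $\det B=1$.

We write $\norm{\cdot}$ and $(\cdot,\cdot)$ for the norm and product of $L^2(\Omega)$, and $\norm{\cdot}_1$ for the norm of $L^1(\Omega)$. Let $H$ and $H^1_{0,\sigma}$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence-free fields. A \emph{datum} is a pair $z_0=(u_0,B_0)$, where $u_0\in H$ and $B_0\in L^2$ has divergence-free columns. It is \emph{non-degenerate} if $B_0\neq0$ almost everywhere. For $z=(u,B)$ we set
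\[
T=u\otimes u-BB^T,\qquad E_0=\tfrac12\norm{z_0}^2,\qquad
\En(t)=\tfrac12\norm{z(t)}^2+\nu\int_0^t\norm{\nabla u}^2ds .
\]

A \emph{weak solution} is a bounded, weakly continuous map $z:[0,\infty)\to H\times L^2$ with $z(0)=z_0$ and $\dv B^j=0$, with $u\in L^2(0,\infty;H^1_{0,\sigma})$ if $\nu>0$, such that
\begin{align}
\iint\big(u\cdot\partial_t\phi+(T-\nu\nabla u):\nabla\phi\big)\,dxdt+(u_0,\phi(0))&=0,\label{momentum}\\
\iint\big(B^j\cdot(\partial_t\psi+u\cdot\nabla\psi)-u\cdot(B^j\cdot\nabla\psi)\big)\,dxdt+(B_0^j,\psi(0))&=0\label{induction}
\end{align}
for all $\phi,\psi\in C_c^\infty(\Omega\times[0,\infty);\Real^d)$ with $\dv\phi=0$. If the columns of $B_0$ lie in $H$, as for a perfectly conducting wall, we require the same of $B(t)$ and allow $\psi\in C_c^\infty(\overline\Omega\times[0,\infty);\Real^d)$. A weak solution with $\En(t)\leq E_0$ for all $t$ is called a \emph{Leray--Hopf solution} if $\nu>0$, and \emph{admissible} if $\nu=0$.

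\subsection{Finite energy data}

\begin{thm}\label{existence}
Let $\nu\geq0$, let $z_0$ be a non-degenerate datum, and let $\epsilon>0$. Then \eqref{system} has infinitely many global weak solutions $z\in C([0,\infty);L^2)$ such that
\[
\En(t)\leq E_0+\epsilon\quad\text{for all }t\geq0,
\]
and such that $\En$ is constant on $[\epsilon,\infty)$.
\end{thm}

The proof is given in Section \ref{s:existence}. Every field $B(t)$ constructed in this paper is either a push-forward of $B_0$ under a volume-preserving bi-Lipschitz map of $\Omega$ onto itself, or a strong $L^2$ limit of such fields. In particular the constraint $\det B=1$ is propagated. Thus, for viscoelasticity, Theorem \ref{existence} applies to all data of finite energy.

We do not prove that one can take $\epsilon=0$ for every datum. In Section \ref{s:leray} we show that this is possible for a dense set of data, and that uniqueness then fails.

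\begin{thm}\label{leray}
Let $\nu>0$. Every non-degenerate datum is an $L^2$ limit of data each of which has infinitely many global Leray--Hopf solutions. These solutions belong to $C([0,\infty);L^2)$ and have non-increasing $\En$, and one of them satisfies the energy equality. If $k=d$ and $\det B_0=1$, the approximating data satisfy this constraint as well.
\end{thm}

Without viscosity the error $\epsilon$ can be paid for at the wall. The next result, proved in Section \ref{s:wall}, concerns ideal MHD in the plane. Recall that smooth data have smooth solutions for a short time \cite{secchi}.

\begin{thm}\label{wall}
Let $\nu=0$, $d=2$, $k=1$, and let $\partial\Omega$ be smooth. Let $\bar z=(\bar u,\bar B)$ be a smooth solution on $\overline\Omega\times[0,t_0]$, tangent to $\partial\Omega$, with non-degenerate datum $z_0$. Suppose that $u_0$ has non-zero circulation along some component of $\partial\Omega$. Then there are infinitely many global admissible weak solutions with datum $z_0$ which are strongly continuous at $t=0$ and satisfy $\En(t)<E_0$ for all $t>0$.
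\end{thm}

Hence the failure of weak--strong uniqueness found in \cite{bsw} is not prevented by a magnetic field, however strong. One may take, for example, a rotational flow in an annulus together with an azimuthal field.

\section{Subsolutions and convex integration}\label{s:sub}

Throughout, $\Ti$ is either $(0,\infty)$ or $(0,\infty)$ with one point removed. The second case is needed only for Theorem \ref{wall}. A \emph{stress} is a field of symmetric $d\times d$ matrices.

\begin{defn}
A \emph{subsolution} is a pair $z=(u,B)\in C([0,\infty);L^2)$, together with a bounded continuous stress $R:\Ti\to L^1(\Omega)$, such that:
\begin{enumerate}
\item[(i)] $z$ satisfies all the conditions for a weak solution, except that $T$ is replaced by $T-R$ in \eqref{momentum};
\item[(ii)] $u\in C^\infty(\Omega\times\Ti)$, and $B(t)\neq0$ almost everywhere for each $t\in\Ti$.
\end{enumerate}
\end{defn}

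The induction equation is not relaxed, and $R$ stands for a missing part of $BB^T$. We call a stress \emph{null} if it is orthogonal to $\nabla\phi$ for all the test fields $\phi$ in \eqref{momentum}. Scalar multiples of $\Id$ are null, and a null stress may be added to $R$.

Let $e$ be a bounded continuous function on $[0,\infty)$, the target for $\En$. We define the \emph{gap} and the \emph{margin} of a subsolution by
\[
g=e-\En,\qquad m=g-C_0\norm{R}_1,
\]
where $C_0=C_0(d)$ is fixed in Section \ref{s:proof}. The subsolution is \emph{strict} for $e$ if $\inf\{m(t):t\in\Ti,\ t\geq s\}>0$ for every $s>0$. The following step is proved in Section \ref{s:proof}.

\begin{prop}\label{step}
Let $(z,R)$ be strict for $e$. Let $J\subset O\Subset\Ti$ with $J$ compact and $O$ open, and let $\delta>0$. Then there is a subsolution $(\tilde z,\tilde R)$, strict for $e$ and equal to $(z,R)$ for $t\notin O$, such that
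\begin{gather*}
\tilde g\leq g/2\ \text{ on }J,\qquad \tilde g\leq g+\delta\ \text{ on }O,\qquad|\tilde g-g|\leq\delta\ \text{ off }O,\\
\Vert\tilde B-B\Vert\leq C(d)\sqrt g,\qquad\norm{\tilde u-u}_{H^1}\leq\delta\qquad\text{on }O.
\end{gather*}
Moreover, $\tilde z-z$ has compact support in $\Omega\times O$.
\end{prop}

\begin{thm}[Subsolution criterion]\label{criterion}
Let $(\bar z,\bar R)$ be strict for $e$, with gap $\bar g$. Then there is a weak solution $z\in C(\Ti;L^2)$ with the same datum such that $\En=e$ on $\Ti$. If $\bar g(t)\to0$ as $t\to0$, then $z$ is strongly continuous at $t=0$.
\end{thm}

\begin{proof}
Exhaust $\Ti$ by compact sets $J_q$, and choose open sets $O_q$ with $J_q\subset O_q\subset J_{q+1}$, $q\geq1$. Starting from $(z_1,R_1)=(\bar z,\bar R)$, apply Proposition \ref{step} repeatedly, with
\[
\delta_q\leq2^{-q}\min\Big\{(1+|O_q|)^{-1},\ \inf_{t\in\Ti,\ t\geq\inf O_q}\bar g(t)\Big\}.
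\]
The $q$-th step does not change the gap before the time $\inf O_q$. Hence $g_q\leq2\bar g$ on $\Ti$ for all $q$.

Fix $t\in\Ti$, and let $p$ be the first index with $t\in O_p$. The steps before $p$ leave $z_q(t)$ unchanged, and each step after $p$ at least halves $g_q(t)$. Therefore $B_q$ converges in $L^2$, locally uniformly on $\Ti$, and $\Vert B_q-\bar B\Vert\leq C\sqrt{\bar g}$. The differences $u_q-\bar u$ converge in $L^\infty(0,\infty;H^1_0)\cap L^2(0,\infty;H^1_0)$. Since $C_0\norm{R_q}_1\leq g_q$, the stresses are uniformly bounded and tend to zero locally uniformly on $\Ti$.

By dominated convergence the limit $z$ satisfies \eqref{momentum} and \eqref{induction}, and $\En=e$ on $\Ti$. For $t\notin\Ti$ we have $z_q(t)=\bar z(t)$ for all $q$. The equations make the $z_q$ weakly equicontinuous, so $z$ is weakly continuous on $[0,\infty)$. The last assertion follows from $\Vert B-\bar B\Vert\leq C\sqrt{\bar g}$ and the uniform convergence of $u_q$.
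\end{proof}

We shall obtain $R$ by duality. Let $S(\phi)=\frac12(\nabla\phi+\nabla\phi^T)$, let $\omega(\phi)$ be the essential supremum of the operator norm of $S(\phi)$, and set
\[
V=\{\phi\in H^1_{0,\sigma}:\omega(\phi)<\infty\}.
\]
Elements of $V$ are extended by zero to $\Real^d$. By Korn's inequality and by mollification, they satisfy
\begin{equation}\label{V}
\norm{\phi}_{W^{1,p}}\leq C_p\,\omega(\phi)\quad(p<\infty),\qquad|(\phi(x)-\phi(y))\cdot(x-y)|\leq\omega(\phi)|x-y|^2 .
\end{equation}
Korn's inequality and the Lax--Milgram lemma also give a bounded linear map $\mathcal R$ from $H^{-1}(\Omega)$ to $L^2$ stresses with $\dv\mathcal Rf=f$.

\begin{lem}\label{duality}
Suppose that $z$ satisfies all the conditions for a subsolution except \eqref{momentum}. Assume that $u\in C^1(\Ti;L^2)$, and that $u\in C(\Ti;H^1)$ if $\nu>0$. Suppose that
\[
\ell_t(\phi):=(\partial_tu,\phi)-\int_\Omega(T-\nu\nabla u):\nabla\phi\,dx
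\]
satisfies $|\ell_t(\phi)|\leq b(t)\omega(\phi)$ for all $\phi\in V$, where $b$ is bounded, continuous and positive on $\Ti$. Then $(z,R)$ is a subsolution for some $R$ with $\norm{R(t)}_1\leq2b(t)$.
\end{lem}

\begin{proof}
The stress $R'=\mathcal R\partial_tu+T-2\nu S(u)$ lies in $C(\Ti;L^1)$, and $\ell_t(\phi)=-\int R':\nabla\phi$. Let $N$ be the space of $L^1$ stresses which annihilate $S(V)$. Since $S(V)=S(H^1_{0,\sigma})\cap L^\infty$ and $S(H^1_{0,\sigma})$ is closed in $L^2$, the space $S(V)$ is weak-$*$ closed in $L^\infty$. So it is the annihilator of $N$. By the Hahn--Banach theorem, the $L^1$ distance from $R'(t)$ to $N$ is at most $b(t)$.

Hence, near each time in $\Ti$, there is a fixed $R''\in N$ with $\norm{R'(t)-R''}_1<2b(t)$. Combining these by a partition of unity in time gives $R$. The weak formulation extends across the times outside $\Ti$, because $u$ is continuous and $R$ is bounded.
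\end{proof}

\section{Existence for Finite Energy Data}\label{s:existence}

For a volume-preserving map $X$ we define the push-forward by $(X_*B)(X(y))=\nabla X(y)B(y)$. A bound on $\omega(u)$ is enough to transport $L^2$ fields.

\begin{lem}\label{flow}
Let $t_0\leq\infty$, and let $u\in L^1(0,t_0;H^1)$ satisfy $u(t)\in V$ for almost every $t$ and $\int_0^{t_0}\omega(u)\,dt<\infty$. Then $u$ has a unique flow $X_t$, which is bi-Lipschitz and preserves volume. The field $B[u](t):=(X_t)_*B_0$ lies in $C([0,t_0);L^2)$, has divergence-free columns, solves \eqref{induction}, and satisfies
\begin{equation}\label{Benergy}
\tfrac12\norm{B(t)}^2=\tfrac12\norm{B_0}^2+\int_0^t\!\!\int_\Omega BB^T:S(u)\,dxds .
\end{equation}
If $u_n\to u$ in $L^1(0,t_0;H^{-1})$ and $\int_0^{t_0}\omega(u_n)\,dt$ is bounded, then $B[u_n](t)\rightharpoonup B[u](t)$ for every $t$. If in addition $\nabla u_n\to\nabla u$ in $L^1(\Omega\times(0,t_0))$, the convergence is strong in $L^2$, uniformly in $t$.
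\end{lem}

\begin{proof}
The flow exists by Peano's theorem. By \eqref{V} it is unique, and $X_t$ and $X_t^{-1}$ have Lipschitz constant at most $K=\exp\int\omega(u)\,dt$. For the flow $X'$ of a second field $u'$ we get in the same way
\begin{equation}\label{flowstab}
\sup|X-X'|\leq K\int_0^{t_0}\norm{u-u'}_{L^\infty}dt .
\end{equation}
Apply this to the spatial mollifications of $u$, whose flows are also $K$-bi-Lipschitz. In the limit we find that $X_t$ preserves volume and that $F=\nabla X$ solves $\partial_tF=\nabla u(X)F$ for almost every $y$. Differentiating $\int FB_0^j\cdot\psi(X,t)\,dy$ and $\int|FB_0|^2dy$ in time gives \eqref{induction} and \eqref{Benergy}. The statements on the divergence and the normal trace follow from $\int B^j\cdot\nabla\varphi=\int B_0^j\cdot\nabla(\varphi\circ X_t)$.

By \eqref{V} and compact embedding, $\norm{\phi}_{L^\infty}\leq\theta\omega(\phi)+C_\theta\norm{\phi}_{H^{-1}}$ on $V$ for every $\theta>0$. So \eqref{flowstab} gives $X_n\to X$ uniformly. Hence $F_n(t)\to F(t)$ weak-$*$ in $L^\infty$, which proves the weak convergence.

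Finally, Gr\"onwall's inequality gives
\[
|F_n-F|(y,t)\leq C\int_0^t|\nabla u_n(X_n)-\nabla u(X)|(y,s)\,ds .
\]
Under the additional hypothesis the right side tends to zero in $L^1(\Omega)$, uniformly in $t$, because the flows preserve volume and converge uniformly. The $F_n$ are bounded, so $F_nB_0\to FB_0$ in $L^2$, uniformly in $t$. The family $\{F(t)B_0\}$ is relatively compact in $L^2$, so the convergence persists after composition with $X_n^{-1}\to X^{-1}$.
\end{proof}

We now add to the momentum equation a friction which dissipates energy at the rate $b(t)\omega(u)$. We choose $b(t)$ proportional to $\int_0^t\omega(u)\,ds$. This keeps $\int\omega(u)\,dt$ bounded although $b(0)=0$.

\begin{prop}\label{friction}
For every datum and every $\kappa>0$ there are $u\in C([0,\infty);H)$ and a continuous function $b:[0,\infty)\to[0,\sqrt{2\kappa E_0}]$ with $b(0)=0$ such that the following holds. We have $u(0)=u_0$, $u(t)\in V$ for almost every $t$, and $\int_0^\infty\omega(u)\,dt<\infty$. The pair $z=(u,B[u])$ satisfies $\En\leq E_0$, and for all $s<t$ and $\phi\in V$,
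\begin{equation}\label{almost}
\Big|(u(t)-u(s),\phi)-\int_s^t\!\!\int_\Omega(T-\nu\nabla u):\nabla\phi\Big|\leq\omega(\phi)\int_s^tb .
\end{equation}
\end{prop}

\begin{proof}
\emph{Approximation.} Choose a countable $H^1$-dense subset of $\{\phi\in V:\omega(\phi)\leq1\}$, and let $V_N$ be the span of its first $N$ elements. On $V_N$, convolve the norm $\omega$ with a smooth even probability density supported in $\{\omega\leq1/N\}$. This gives a smooth convex function $\Phi_N$ with
\[
|D\Phi_N(v)\phi|\leq\omega(\phi),\qquad D\Phi_N(v)v\geq\Phi_N(v)-\Phi_N(0)\geq\omega(v)-1/N .
\]
We look for $u_N(t)\in V_N$, starting from the $L^2$ projection of $u_0$, such that
\[
\frac d{dt}(u_N,\phi)=\int_\Omega(T_N-\nu\nabla u_N):\nabla\phi\,dx-b_N(t)D\Phi_N(u_N)\phi\qquad(\phi\in V_N).
\]
Here $T_N$ is formed from $z_N=(u_N,B[u_N])$, and $b_N(t)=\kappa\int_0^t\omega(u_N)\,ds$. By Lemma \ref{flow}, the right side depends continuously on the past of $u_N$ and is bounded on bounded sets. So Schauder's theorem gives a solution, which continues as long as it is bounded. Taking $\phi=u_N$ and using \eqref{Benergy}, we obtain
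\begin{equation}\label{galerkin}
\En_N(t)+\frac{b_N(t)^2}{2\kappa}\leq E_0+\frac tNb_N(t).
\end{equation}
Thus $u_N$ is global, and $\En_N$ and $b_N$ are bounded on bounded time intervals, uniformly in $N$.

\emph{Passage to the limit.} The functions $(u_N,\phi)$, $\phi\in\bigcup_MV_M$, are equicontinuous. Along a subsequence, $u_N\to u$ weakly in $H$, locally uniformly in time, and $b_N\to b$ pointwise. The function $b$ is non-decreasing. By Fatou's lemma, $u(t)\in V$ and $\kappa\omega(u)\leq b'$ almost everywhere. By Lemma \ref{flow}, $z_N(t)\rightharpoonup z(t)=(u,B[u])(t)$ for every $t$. Define the bounded function
\[
D(t)=\limsup_{N\to\infty}\tfrac12\norm{z_N(t)-z(t)}^2 .
\]
From \eqref{galerkin} we get
\begin{equation}\label{upper}
\En(t)+D(t)+\frac{b(t)^2}{2\kappa}\leq E_0 .
\end{equation}
In particular $b\leq\sqrt{2\kappa E_0}$ and $\int_0^\infty\omega(u)\,dt<\infty$.

Up to terms linear in $z_N-z$, the difference $T_N-T$ equals $(u_N-u)\otimes(u_N-u)-(B_N-B)(B_N-B)^T$. Therefore
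\begin{equation}\label{defect}
\text{\eqref{almost} holds with $b+2D$ in place of $b$.}
\end{equation}
This follows first for $\phi\in\bigcup_MV_M$. It extends to all $\phi\in V$ by the choice of the $V_M$ and dominated convergence.

\emph{The defect vanishes.} Write $f^h(t)=\frac1h\int_t^{t+h}f$. Using \eqref{defect} on $(t,t+h)$ with $\phi=u^h(t)$, we find
\[
\frac d{dt}\frac12\Vert u^h\Vert^2\geq\int_\Omega T^h:S(u^h)\,dx-\nu\Vert\nabla u^h\Vert^2-(b+2D)^h\,\omega(u)^h .
\]
We integrate in time and let $h\to0$. The first and third terms on the right are bounded by $C\omega(u)^h$, which converges in $L^1$, and they converge for almost every time. Also $\liminf\Vert u^h(0)\Vert\geq\norm{u_0}$ by weak continuity. Adding \eqref{Benergy}, and using $\int u\otimes u:\nabla u=0$, we obtain
\begin{equation}\label{lower}
\En(t)\geq E_0-\int_0^t(b+2D)\omega(u)\,ds\qquad\text{for almost every }t .
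\end{equation}
Since $\kappa\omega(u)\leq b'$, we have $\int_0^tb\,\omega(u)\leq b(t)^2/2\kappa$. So \eqref{upper} and \eqref{lower} give $D(t)\leq2\int_0^tD\,\omega(u)$ almost everywhere. Hence $D=0$ almost everywhere, which proves \eqref{almost}.

It also follows that, for almost every $t$,
\[
\frac{b(t)^2}{2\kappa}=\int_0^tb\,\omega(u)\,ds=E_0-\En(t).
\]
The monotone function $b$ is therefore continuous on $[0,\infty)$, with $b(0)=0$. Moreover $\norm{u}^2$ agrees almost everywhere with a continuous function $c$.

\emph{Continuity in time.} Fix $s\geq0$. Since $\omega(u)+\nu\norm{\nabla u}^2$ is integrable, there are times $t_h\in(s,s+h)$ with
\[
\norm{u(t_h)}^2=c(t_h),\qquad h\big(\omega(u(t_h))+\nu\norm{\nabla u(t_h)}^2\big)\to0\quad\text{as }h\to0 .
\]
Then \eqref{almost} with $\phi=u(t_h)$ gives $(u(t_h)-u(s),u(t_h))\to0$. By weak continuity, $c(s)=\norm{u(s)}^2$. So $\norm u$ is continuous, and $u$ is strongly continuous.
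\end{proof}

It remains to make the velocity smooth in the interior.

\begin{prop}\label{subsolution}
For every non-degenerate datum and every $\epsilon>0$ there is a subsolution with $\Ti=(0,\infty)$ such that $\En+C_0\norm R_1\leq E_0+\epsilon$, and $\norm{R(t)}_1\to0$ as $t\to0$.
\end{prop}

\begin{proof}
Take $z$ and $b$ from Proposition \ref{friction}, and set $\delta(t)=\delta_0te^{-t}$ with $\delta_0>0$.

Let $\{\chi_j(t)\}$ be a locally finite smooth partition of unity on $(0,\infty)$ with compact supports. Put $v=\sum\chi_ju_j$, where $u_j$ is a mollification of $u$ in time. Then
\[
\partial_tv=\sum\chi_j\partial_tu_j+\sum\chi_j'(u_j-u).
\]
Recall that $u$, $T$ and $b$ are continuous with values in $L^2$, $L^1$ and $\Real$. If the mollification scales are small enough, then $\norm{v-u}\leq\delta(t)$, and \eqref{almost} gives
\[
\Big|(\partial_tv,\phi)-\int_\Omega(T-\nu\nabla v):\nabla\phi\,dx\Big|\leq(b(t)+\delta(t))\,\omega(\phi)\qquad(\phi\in V).
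\]
We may also arrange that $\int\omega(v)\,dt\leq\int\omega(u)\,dt+\delta_0$, and that $\nabla(v-u)$ has norm at most $\delta_0$ in $L^1_tL^2_x$, and in $L^2_tL^2_x$ if $\nu>0$.

Next, write $v=\dv A$ with the antisymmetric potential $A_{il}=\Delta^{-1}(\partial_lv_i-\partial_iv_l)$ on $\Real^d$. It is smooth in $t>0$ with values in $W^{2,p}_{loc}\subset C^1$, $p>d$. Let $\{\zeta_j(x,t)\}$ be a locally finite smooth partition of unity on $\Omega\times(0,\infty)$ with compact supports. Let $A_j$ be a spatial mollification of $A$, and set
\[
\bar u=\sum_j\dv(\zeta_jA_j)=v+\sum_j\dv\big(\zeta_j(A_j-A)\big).
\]
This field is smooth. Each term of the last sum is compactly supported and divergence-free, and it tends to zero in $C^1_tH^1_x$ with its mollification scale. Moreover, $S(\bar u)$ differs from $\sum\zeta_jS(\dv A_j)$ by terms which contain only $A_j-A$ and $\nabla(A_j-A)$. So for small scales $\bar u(t)\in V$, and
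\[
\norm{\bar u-v}_{H^1}+\norm{\partial_t(\bar u-v)}\leq\delta(t),\qquad\omega(\bar u)\leq\omega(v)+\delta(t).
\]

Let $\bar z=(\bar u,B[\bar u])$. It is continuous on $[0,\infty)$, with $\bar z(0)=z_0$, and its field is non-zero almost everywhere. By Lemma \ref{flow}, $\bar z\to z$ in $L^2$ and $\bar\En\to\En$ as $\delta_0\to0$, uniformly in $t\geq0$. Lemma \ref{duality} applies to $\bar z$ with the bound
\[
b(t)+C\delta(t)+C\Vert\bar T(t)-T(t)\Vert_1 .
\]
This tends to zero as $t\to0$. It is uniformly small if we choose first $\kappa$ and then $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Apply Proposition \ref{subsolution} with $\epsilon/2$, and put
\[
\rho(t)=\sup_{0<s\leq t}\big(\En+C_0\norm R_1-E_0\big)_+(s),\qquad e(t)=E_0+\min\{\epsilon,\rho(t)+t\}.
\]
The margin is at least $\min\{\epsilon/2,t\}$, and the gap tends to zero as $t\to0$. Theorem \ref{criterion} gives a solution in $C([0,\infty);L^2)$ with $\En=e$. Replacing $\epsilon$ by smaller numbers gives infinitely many.
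\end{proof}

\section{Non-Uniqueness of Leray--Hopf Solutions}\label{s:leray}

\begin{proof}[Proof of Theorem \ref{leray}]
The subsolution $(z_1,R_1)$ of Proposition \ref{subsolution} is strict for $e\equiv E_0+2\epsilon$. Choose $t_1>0$ so small that $g_1\leq3\epsilon$ and $\norm{z_1-z_0}\leq\epsilon$ on $(0,2t_1]$. We close the gap at the single time $t_1$ by applying Proposition \ref{step} with
\[
J_q=\{|t-t_1|\leq2^{-q}t_1\},\qquad O_q=\{|t-t_1|<\tfrac322^{-q}t_1\},\qquad q\geq1 .
\]
Let $\mu_p>0$ be the infimum of the margin of $(z_p,R_p)$ over $t\geq t_1$. We take $\delta_q=2^{-q-1}\min\{\epsilon,\mu_1,\dots,\mu_q\}$.

Since $O_{q+1}\subset J_q$, we have $g_q\leq3\epsilon2^{1-q}$ on $O_q$. Hence $z_q$ converges in $L^2$, uniformly in time, to a limit $z$ with
\[
\norm{z(t_1)-z_0}\leq C(\sqrt\epsilon+\epsilon),\qquad\En(t_1)=e .
\]
Near each $t\neq t_1$ the sequence $(z_q,R_q)$ is eventually constant. So $z$ is a subsolution on $(t_1,\infty)$ with datum $z(t_1)$. If $t>t_1$ and $t\notin O_p$, the steps $q\geq p$ change the margin at time $t$ by at most $\mu_p/2$ in total. Thus, after shifting $t_1$ to the origin, $z$ is strict for the constant target $e^*=\frac12\norm{z(t_1)}^2$. Its gap tends to zero at the new initial time.

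It is then also strict for $e^*-\mu\min\{(t-1)_+,1\}$, for all small $\mu\geq0$. For each such $\mu$, Theorem \ref{criterion} gives a strongly continuous solution with datum $z(t_1)$ whose $\En$ is this function. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{The Ideal Fluid near a Wall}\label{s:wall}

As in \cite{bsw}, we slow the fluid down in a layer whose width grows linearly in time. We do so by sliding the fluid along the wall, so that the induction equation remains exact.

\begin{proof}[Proof of Theorem \ref{wall}]
Let $\Gamma$ be the given component of $\partial\Omega$, of length $L$, and let $r$ be the distance to $\Gamma$. Near $\Gamma$ let $\tau=\pm\nabla^\perp r$, with the sign chosen so that $\gamma=\int_\Gamma u_0\cdot\tau>0$. Let $\Psi(\cdot,s)$ be the flow of $\tau$; it preserves $r$.

Fix a smooth function $\Theta\geq0$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. For $\delta,\lambda>0$ and small $t$, put
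\[
\sigma(r,t)=-\delta t\,\Theta\Big(\frac r{\lambda t}\Big),\qquad Z_t(x)=\Psi\big(x,\sigma(r(x),t)\big).
\]
Then $\partial_t\sigma=-\delta\theta(r/\lambda t)$, where $\theta(s)=\Theta(s)-s\Theta'(s)$ and $\int\theta=2\int\Theta>0$. The map $Z_t$ is the time-one flow of the divergence-free field $\sigma\tau$. It is the identity outside the layer $\Gamma_t=\{r<\lambda t\}$. Define
\[
u=\partial_t\sigma\,\tau+(Z_t)_*\bar u,\qquad B=(Z_t)_*\bar B .
\]
Since $u$ is the velocity of $Z_t$ composed with the flow of $\bar u$, the induction equation holds.

If $v$ is smooth and tangent to $\Gamma$, then $v\cdot\nabla r=rv_1$ with $v_1$ smooth, and
\[
\big((Z_t)_*v\big)(Z_t(x))=\nabla_x\Psi(x,\sigma)v(x)+r\partial_r\sigma\,v_1(x)\,\tau(Z_t(x)).
\]
So $(Z_t)_*v$ is a smooth function of $(x,t,\sigma,r\partial_r\sigma)$, which equals $v$ when the last two arguments vanish. Both of these are $O(t)$ and have bounded time derivatives. Consequently, in $\Gamma_t$,
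\[
u=\bar u-\delta\theta\tau+u',\qquad u'=O(t),\quad\partial_tu'=O(1),\qquad B=\bar B+O(t).
\]
The constants in these $O$-terms may depend on $\delta$ and $\lambda$. The smooth solution conserves energy, so
\[
\En(t)=E_0+\lambda t\Big(-\delta\gamma\int\theta+\tfrac12\delta^2L\int\theta^2\Big)+O(t^2).
\]
We fix $\delta$ so small that the bracket equals $-c<0$.

Next we estimate the functional $\ell_t$ of Lemma \ref{duality}, which vanishes for $\bar z$. Let $\phi\in V$. Applying \eqref{V} with points $y$ in an exterior cone gives $|\phi|\leq Cr\,\omega(\phi)$ near $\Gamma$. Hence
\[
\int_{\Gamma_t}|\phi|\,dx\leq C\lambda^2t^2\omega(\phi).
\]
Since $|\partial_t^2\sigma|\leq C/t$, the term $(\partial_t(u-\bar u),\phi)$ is at most $(C\lambda^2t+O(t^2))\omega(\phi)$, with $C$ independent of $\lambda$. Furthermore, in $\Gamma_t$,
\[
T-\bar T=f\,\tau\otimes\tau+O(t),\qquad f=\delta^2\theta^2-2\delta\theta\,\bar u\cdot\tau .
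\]
The divergence of $f\tau\otimes\tau$ is bounded, because only tangential derivatives fall on $f$. So $T-\bar T$ contributes $O(t^2)\omega(\phi)$.

Lemma \ref{duality}, whose proof is local in time, now gives a stress with $\norm{R(t)}_1\leq2C\lambda^2t+O(t^2)$. Choosing first $\lambda$ and then $t_1$ small, we obtain
\[
\En(t)+C_0\norm{R(t)}_1\leq E_0-2c_0t\quad\text{on }(0,t_1],\qquad c_0=c\lambda/4 .
\]
For $t>t_1$ we continue with the subsolution of Proposition \ref{subsolution}, with datum $z(t_1)$ and $\epsilon=c_0t_1/2$. The result is a subsolution with $\Ti=(0,\infty)\setminus\{t_1\}$. It is strict for $e(t)=E_0-\mu\min\{t,t_1\}$ whenever $0<\mu\leq c_0$, and its gap tends to zero as $t\to0$. Theorem \ref{criterion} gives a solution for each such $\mu$. At $t=t_1$ we have $\En\leq e$ by weak continuity.
\end{proof}

\section{Generating Stress by Stretching}\label{s:proof}

This section is devoted to the proof of Proposition \ref{step}. We use repeatedly the following form of the Riemann--Lebesgue lemma. If $p$ is continuous and $1$-periodic, $\xi\neq0$, and $G$ is continuous from a compact time interval to $L^1$, then
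\[
\int p(\lambda\xi\cdot y)G(y,t)\,dy\to\Big(\int_0^1p\Big)\int G(y,t)\,dy\qquad\text{as }\lambda\to\infty,
\]
uniformly in $t$. We begin with a single shear.

\begin{lem}\label{shear}
Let $U\subset\Real^d$ be bounded and open, $I$ an open interval, and $a\in C_c^\infty(U\times I)$. Let $\xi\perp l$ be unit vectors, and let $h$ be smooth and $1$-periodic with mean zero. For large $\lambda$ there is a smooth family of volume-preserving diffeomorphisms $Y_t$ of $U$, equal to the identity outside $\supp a$, such that $w=\partial_tY\circ Y^{-1}$ satisfies
\[
|w|+|\partial_tw|=O(\lambda^{-1}),\qquad\nabla w=\partial_ta\,h(\lambda\xi\cdot y)\,l\otimes\xi+O(\lambda^{-1}).
\]
If $\partial_ta(\cdot,t)=0$, then $w(\cdot,t)=0$. For every $Q\in L^2(U;\Real^{d\times k})$,
\[
\sup_t\big\Vert(Y_t)_*Q-Q-a\,h(\lambda\xi\cdot y)\,l\otimes Q^T\xi\big\Vert\to0\qquad\text{as }\lambda\to\infty .
\]
\end{lem}

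\begin{proof}
Let $P$ be periodic with $P''=h$, and put $\mu=1/\lambda$. For each fixed $t$, let $Y_t$ be the time-one flow of the divergence-free field
\[
\mu^2(l\,\partial_\xi-\xi\,\partial_l)\big(aP(\lambda\xi\cdot y)\big)=\mu K(y,\lambda\xi\cdot y,t,\mu),
\]
where $K(y,\vartheta,t,\mu)=aP'(\vartheta)l+\mu P(\vartheta)(l\,\partial_\xi a-\xi\,\partial_la)$. The trajectory starting at $y$ is $y+\mu Z(s)$, where, with $\vartheta=\lambda\xi\cdot y$,
\[
\frac{dZ}{ds}=K(y+\mu Z,\vartheta+\xi\cdot Z,t,\mu),\qquad Z(0)=0 .
\]
For $\mu=0$ the solution is $Z=saP'(\vartheta)l$. By smooth dependence on the parameters $(y,\vartheta,t,\mu)$,
\[
Y_t(y)=y+\mu aP'(\lambda\xi\cdot y)\,l+\mu^2Z_1(y,\lambda\xi\cdot y,t,\mu),
\]
with $Z_1$ smooth, and periodic in its second argument. Hence $Y-y$, $\partial_tY$ and $\partial_t^2Y$ are $O(\mu)$, and $\xi\cdot(Y-y)=O(\mu^2)$. Moreover
\[
\nabla Y=\Id+ah\,l\otimes\xi+O(\mu),\qquad\nabla\partial_tY=\partial_ta\,h\,l\otimes\xi+O(\mu).
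\]
The claims on $w$ follow from $(l\otimes\xi)^2=0$ and the identities
\[
\nabla w(Y)=\nabla\partial_tY(\nabla Y)^{-1},\qquad\partial_tw(Y)=\partial_t^2Y-\nabla w(Y)\partial_tY .
\]
The last claim follows because $Q\circ Y_t^{-1}\to Q$ in $L^2$, uniformly in $t$.
\end{proof}

A rapidly oscillating stress is almost null if it is tangential to the layers.

\begin{lem}\label{oscillation}
Let $\mathcal U\subset\Omega\times\Ti$ be open. On $\mathcal U$ let $\varphi$ be smooth with $\nabla\varphi\neq0$, and let $\Sigma$ be a smooth stress with $\Sigma\nabla\varphi=0$. Let $G\in C_tL^1_x$ be scalar with compact support in $\mathcal U$, and let $p$ be smooth and $1$-periodic with mean zero. Then $p(\lambda\varphi)G\Sigma$ is the sum of a null stress and a stress which tends to zero in $C_tL^1_x$ as $\lambda\to\infty$. Both vanish at the times not met by $\mathcal U$.
\end{lem}

\begin{proof}
By approximation in $C_tL^1_x$ we may assume that $G\in C_c^\infty(\mathcal U)$. Then $\dv(p(\lambda\varphi)G\Sigma)=p(\lambda\varphi)\dv(G\Sigma)$. An integration by parts shows that this is $O(\lambda^{-1})$ in $H^{-1}$, uniformly in $t$. Now apply $\mathcal R$.
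\end{proof}

The next lemma is the core of the construction. A first shear makes the field strong in sparse thin layers, and is then held fixed. A second shear acts only inside these layers, where a small motion produces a large stress.

Let $(z,R)$ be a subsolution, let $U\Subset\Omega$ be open, and let $I\Subset\Ti$ be an open interval containing $t_*$. Suppose that the flow $X_t$ of $u$ with $X_{t_*}=\mathrm{id}$ is defined on $\overline U\times\overline I$, with values in $\Omega$, and that $|\nabla X_t-\Id|\leq\eta\leq\frac1{10}$ there. We then call $\mathcal U=\{(X_t(y),t):y\in U,\ t\in I\}$ an \emph{$\eta$-tube}.

\begin{lem}\label{tube}
Let $\mathcal U$ be an $\eta$-tube, $0\leq f\in C_c^\infty(\mathcal U)$, $|n|=1$ and $\delta>0$. There is a subsolution $(\tilde z,\tilde R)$, with $\tilde z-z$ compactly supported in $\mathcal U$ and $\tilde R=R$ for $t\notin I$, such that for all $t\in I$
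\begin{gather*}
\Vert\tilde R-R+f\,n\otimes n\Vert_1+\big|\Vert\tilde B\Vert^2-\norm B^2-\norm f_1\big|\leq C\eta\norm f_1+\delta,\\
\Vert\tilde B-B\Vert^2\leq C\norm f_1+\delta,\qquad\norm{\tilde u-u}_{H^1}\leq\delta,
\end{gather*}
where $C=C(d)$.
\end{lem}

\begin{proof}
\emph{Choice of the data.} Let $B_*=B(t_*)$ on $U$. Testing \eqref{induction} with transported one-forms shows that $B(t)=(X_t)_*B_*$ in $\mathcal U$. Since $B_*\neq0$ almost everywhere, Fubini's theorem shows that, for almost every direction $n$,
\[
\beta:=B_*^Tn\neq0\quad\text{almost everywhere in }U .
\]
Moving $n$ by less than $\eta$, we may assume that this holds. Fix a unit vector $l\perp n$.

There is $A\in C_c^\infty(U\times I)$ such that $G=A^2|\beta|^2$ is as close as we wish to $f(X_t(y),t)$ in $C_tL^1_y$. Indeed, take the product of a smooth approximate square root of the latter function and a smooth $\alpha(y)$ for which $\alpha^2|\beta|^2$ is close to $1$ in $L^1$. Such an $\alpha$ is obtained by truncating $|\beta|^{-1}$ and then mollifying.

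We fix $A$. Choose $\zeta\in C_c^\infty(U)$ and $\chi\in C_c^\infty(I)$ equal to $1$ near the two projections of $\supp A$. For large $M$, let $h$ be smooth and $1$-periodic with
\[
\int_0^1h=0,\qquad\int_0^1h^2=1,\qquad\int_0^1h^4=M^2 .
\]
We abbreviate $h_1=h(\lambda_1n\cdot y)$ and $h_2=\sqrt2\sin(2\pi\lambda_2l\cdot y)$. Below, $o(1)$ denotes a quantity which tends to zero, uniformly in $t$, when first $\lambda_2\to\infty$ and then $\lambda_1\to\infty$, with $M$ fixed. The constant $C_A$ does not depend on $M$, $\lambda_1$ or $\lambda_2$.

\emph{The two shears.} We apply Lemma \ref{shear} twice.
\begin{itemize}
\item $Y_1$ has normal $n$, direction $l$, oscillating factor $h_1$, and amplitude $M^{-1/2}\zeta\chi$.
\item $Y_2$ has normal $l$, direction $n$, oscillating factor $h_2$, and amplitude $M^{-1/2}Ah_1$.
\end{itemize}
At the times when $Y_2$ is not the identity, $Y_1$ does not depend on $t$. So $Y=Y_2\circ Y_1$ has velocity $w=w_1+w_2$, and $w_1$ and $w_2$ have disjoint supports in time. In $\mathcal U$ we set
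\[
u'=(X_t)_*w,\qquad\tilde u=u+u',\qquad\tilde B=(X_t\circ Y_t)_*B_*,
\]
and outside $\mathcal U$ we put $\tilde z=z$. Since $\tilde u$ is the velocity of $X_t\circ Y_t$, the pair $\tilde z$ solves the induction equation. It is divergence-free, and $\tilde B\neq0$ almost everywhere.

\emph{The velocity.} By Lemma \ref{shear} and $\int h^2=1$, the $L^2$ norms of $\nabla w_1$ and $\nabla w_2$ are at most $C_AM^{-1/2}+o(1)$. Hence
\begin{equation}\label{smallu}
\norm{u'}_{H^1}\leq C_AM^{-1/2}+o(1).
\end{equation}
At the point $X_t(y)$ we have $(\partial_t+u\cdot\nabla)u'=\partial_t(\nabla X\,w)$. Therefore
\[
F:=(\partial_t+u\cdot\nabla)u'+u'\cdot\nabla u+u'\cdot\nabla u'=o(1)\quad\text{in }L^\infty .
\]
The momentum equation holds for $\tilde z$ with the stress
\begin{equation}\label{newR}
R-(\tilde B\tilde B^T-BB^T)+\mathcal RF-2\nu S(u').
\end{equation}

\emph{The field.} In $L^2$ we have $(Y_1)_*B_*=B_*+M^{-1/2}\zeta\chi h_1\,l\otimes\beta+o(1)$. The amplitude of $Y_2$ is bounded independently of $\lambda_1$. Applying $Y_2$ therefore gives
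\[
Y_*B_*=B_*+W+W',\qquad W=M^{-1}Ah_1^2h_2\,n\otimes\beta,
\]
where
\[
W'=M^{-1/2}h_1\big(\zeta\chi\,l\otimes\beta+Ah_2\,n\otimes B_*^Tl\big)+o(1).
\]
From the moments of $h$ we obtain
\[
\norm{W}^2=\norm G_1+o(1),\quad\norm{W'}\leq C_AM^{-1/2}+o(1),\quad\big\Vert|B_*||W|\big\Vert_1\leq C_AM^{-1}+o(1).
\]
This proves the bound on $\Vert\tilde B-B\Vert$. We now regard all functions of $y$ as functions of $x=X_t(y)$, and put $\hat n=\nabla X\,n$ and $p_1=M^{-2}h_1^4$. The profile of $p_1$ has mean one. The estimates above show that
\begin{equation}\label{maxwell}
\big\Vert\tilde B\tilde B^T-BB^T-p_1h_2^2\,G\,\hat n\otimes\hat n\big\Vert_1\leq C_AM^{-1/2}+o(1).
\end{equation}
Taking the trace and using $|\hat n-n|\leq\eta$ gives the bound on $\Vert\tilde B\Vert^2-\norm B^2$.

\emph{The oscillating part of the stress.} The two phases are $\varphi_1=n\cdot X_t^{-1}$ and $\varphi_2=l\cdot X_t^{-1}$. Let $N=\nabla\varphi_1/|\nabla\varphi_1|$. Then $\hat n\cdot\nabla\varphi_2=0$ and $|N-n|\leq C\eta$. We decompose
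\begin{align*}
p_1h_2^2\,G\,\hat n\otimes\hat n={}&(h_2^2-1)\,p_1G\,\hat n\otimes\hat n+(p_1-1)\,G\,(N\otimes N-\Id)\\
&+(p_1-1)\,G\,\Id+p_1G\,(\hat n\otimes\hat n-N\otimes N)+G\,N\otimes N .
\end{align*}
By Lemma \ref{oscillation}, with the phases $\varphi_2$ and $\varphi_1$ respectively, the first two terms are $o(1)$ in $L^1$ up to null stresses. The third term is null. The fourth has $L^1$ norm at most $C\eta\norm G_1+o(1)$. The fifth is within $C\eta\norm G_1+\norm{G-f}_1$ of $f\,n\otimes n$.

We define $\tilde R$ by removing these null stresses from \eqref{newR}. In view of \eqref{smallu} and \eqref{maxwell}, the lemma follows on choosing $A$, $M$, $\lambda_1$ and $\lambda_2$, in this order.
\end{proof}

We next remove the restriction to short times.

\begin{lem}\label{rankone}
Let $(z,R)$ be a subsolution, $O\Subset\Ti$ open, $0\leq f\in C_c^\infty(\Omega\times O)$, $|n|=1$ and $\delta>0$. There is a subsolution $(\tilde z,\tilde R)$, with $\tilde z-z$ compactly supported in $\Omega\times O$ and $\tilde R=R$ for $t\notin O$, such that for all $t\in\Ti$
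\begin{gather*}
\Vert\tilde R-R+f\,n\otimes n\Vert_1+\big|\tilde\En-\En-\tfrac12\norm f_1\big|+\norm{\tilde u-u}_{H^1}\leq\delta,\\
\Vert\tilde B-B\Vert\leq C(d)\norm f_1^{1/2}+\delta .
\end{gather*}
\end{lem}

\begin{proof}
We first prove the statement for a suitable part of $f$. Let $\theta$ be smooth and $1$-periodic, supported in $(0,\frac12)+\mathbb Z$, with $0\leq\theta\leq1$ and mean $\frac13$. For $i\in\mathbb Z$ put $\theta_i(x)=\theta(\lambda x_1+i/2)$. If $\lambda$ is large, then $\norm{f\theta_i}_1\geq\frac13\norm f_1-\delta$ at all times. The spatial projections of $\supp(f\theta_0)$ and $\supp(f\theta_1)$ have neighbourhoods $U_0,U_1\Subset\Omega$ with disjoint closures.

Let $\chi\in C_c^\infty(-1,1)$, with $0\leq\chi\leq1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $s>0$ put $f_i=f\theta_i\chi(t/s-i)$. Given $\eta$, take $s$ small. Then each non-zero $f_i$ is supported in an $\eta$-tube based on $U_{i\bmod2}$, over the interval $(s(i-1),s(i+1))\subset O$. These finitely many tubes are disjoint: those of equal parity are disjoint in time, and those of different parity are disjoint in space.

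So we may apply Lemma \ref{tube} in each tube. As $\eta$ and the errors in that lemma are arbitrarily small, this proves the statement for $f'=\sum f_i$ in place of $f$. Here we use that a perturbation of $u$ which is small in $C_tH^1_x$ and supported in $O$ changes $\En$ little at all times.

The remainder $f-f'$ is smooth and non-negative, and $\norm{f-f'}_1\leq\frac23\norm f_1+\delta$ at every time. We repeat the construction for the remainder, with the new subsolution. After $j$ rounds the remainder has norm at most $(\frac23)^j\norm f_1+3\delta$. The changes of $B$ add up to at most $C\sum_i(\frac23)^{i/2}\norm f_1^{1/2}$, plus an error which vanishes with $\delta$. It suffices to choose first $j$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Let $e_1,\dots,e_d$ be the standard basis, and let $n_j$ run through the $d^2$ vectors $e_i$ and $(e_i\pm e_{i'})/\sqrt2$, $i<i'$. The matrices $n_j\otimes n_j$ span the symmetric matrices, and their sum is $d\,\Id$. Choose linear functionals $c_j$ such that $\Sigma=\sum c_j(\Sigma)\,n_j\otimes n_j$ for all symmetric $\Sigma$, and choose $C_1$ with $d|c_j(\Sigma)|\leq C_1|\Sigma|$. We define
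\[
C_0=\sqrt d+dC_1 .
\]
In what follows, $o(1)$ denotes errors which we can make as small as we wish, uniformly in $t$.

Approximate $R$ in $C(\overline O;L^1)$ by a smooth stress $\Sigma$ with compact support in $x$. Choose a smooth function $\sigma\geq C_1|\Sigma|$, with compact support in $x$, such that $\norm\sigma_1\leq C_1\norm\Sigma_1+o(1)$. Then
\[
\tfrac12\int_\Omega(\operatorname{tr}\Sigma+d\sigma)\,dx\leq\tfrac12C_0\norm R_1+o(1)\leq\tfrac12g+o(1)\qquad\text{on }O .
\]
Since $g$ is continuous and positive on $\overline O$, we can increase $\sigma$ so that the left side equals $\frac34g+o(1)$.

Let $\chi\in C_c^\infty(O)$, with $0\leq\chi\leq1$ and $\chi=1$ on $J$. Put $f_j=\chi\,(c_j(\Sigma)+\sigma/d)\geq0$. Then
\[
\sum_jf_j\,n_j\otimes n_j=\chi\,(\Sigma+\sigma\Id),\qquad\tfrac12\sum_j\norm{f_j}_1=\tfrac34\chi g+o(1).
\]
Apply Lemma \ref{rankone} successively to the pairs $(f_j,n_j)$, and discard the null stress $\chi\sigma\Id$. The resulting subsolution satisfies
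\begin{gather*}
\Vert\tilde R-(1-\chi)R\Vert_1=o(1),\qquad\tilde g=(1-\tfrac34\chi)g+o(1),\\
\Vert\tilde B-B\Vert\leq C\sqrt g+o(1),\qquad\norm{\tilde u-u}_{H^1}=o(1).
\end{gather*}
In particular,
\[
\tilde m\geq(1-\chi)m+\tfrac14\chi g-o(1)\geq\tfrac14m-o(1).
\]
Nothing changes before the time $\inf O$, and after that time $m$ and $g$ are bounded away from zero. So all the assertions hold once the errors are small enough.
\end{proof}

\begin{rem}
The error $\epsilon$ in Theorem \ref{existence} arises only near $t=0$. By time $t$ the friction of Proposition \ref{friction} has extracted the energy $b(t)^2/2\kappa$, whereas its removal costs energy of order $b(t)$. Whether every datum has a Leray--Hopf solution therefore remains open. For $\nu>0$, some non-degeneracy of $B_0$ is essential to the method, since the system reduces to the Navier--Stokes equations wherever $B$ vanishes. The Oldroyd-B model with finite relaxation time is not covered either, because there the field is not frozen in.
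\end{rem}

\end{document}
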